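\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\renewcommand{\d}{{\mathrm d}}
\newcommand{\m}{\mathrm m}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Mahler measure identities for cusp forms of every weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $k\ge3$ we give an explicit irreducible polynomial in $k$ variables which defines a Kuga--Sato variety, up to an involution, and we evaluate its Mahler measure in terms of $L$-values of cusp forms of weights up to $k$. The formula in twelve variables contains $L(\Delta,12)/\pi^{12}$. We extend the construction to higher level, and show that every newform of odd level and even weight $k\ge4$ occurs in such a formula.
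\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and previous results}
The Mahler measure $\m(P)$ of a polynomial $P$ is the mean value of $\log|P|$ on the unit torus. Since the work of Deninger \cite{De}, one expects that for well chosen $P$ it is a special value of the $L$-function of the hypersurface $P=0$. When the hypersurface is attached to a cusp form $f$, the basic value is
\begin{equation}\label{mellin}
L'(f,0)=\int_0^\infty f(iu)\,\frac{\d u}{u}.
\end{equation}
For Ramanujan's function we have $L'(\Delta,0)=11!\,(2\pi)^{-12}L(\Delta,12)$.

Identities of this type were proved in weight two by Rodriguez-Villegas \cite{RV} and by Rogers and Zudilin \cite{RZ}. In weight three there are results of Bertin \cite{Ber}, and of Brunault and Neururer \cite{BN}, who treated several elliptic modular surfaces. Papanikolas, Rogers and Samart \cite{PRS} obtained an identity in weight four. Brunault and Wang recently proved the conjectures of Rodriguez-Villegas on linear forms, which involve weights three and four (see \cite[\S1.1]{Zh}). We know of no published identity for a cusp form of larger weight. There are families in arbitrarily many variables \cite{La}, \cite{Na}, \cite{GT}, but they produce Dirichlet $L$-values.

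Rogers \cite{Ro} found explicit period integrals for $L(\Delta,k)$ when $k\ge12$. He then asked for a relation between $L(\Delta,12)/\pi^{12}$ and the Mahler measure of a polynomial in twelve variables, and predicted that the polynomial should be a model of the variety which Deligne attached to $\Delta$. That variety is a Kuga--Sato variety \cite{Del}. For a subgroup $\Gamma\subset\Gamma_1(4)$ of finite index, the Kuga--Sato variety $W_k(\Gamma)$ is, birationally, the $(k-2)$-fold fibre power of the universal elliptic curve over the modular curve of $\Gamma$. Brunault \cite{Br} computed regulator integrals on such varieties in every weight. To obtain a Mahler measure, one also needs an equation whose roots can be located when all but one of the variables lie on the unit circle. We provide such equations in every dimension.

\subsection{Main results}
The summation polynomials of Semaev \cite{Se}, for the curve $y^2=x^3+Ax^2+x$, are given by $S_2=x_1-x_2$ and
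\begin{align*}
S_3&=(x_1x_2+x_2x_3+x_3x_1-1)^2-4x_1x_2x_3(x_1+x_2+x_3+A),\\
S_{n+1}&=\Res_Y\bigl(S_n(x_1,\dots,x_{n-1},Y),\,S_3(Y,x_n,x_{n+1})\bigr)\qquad(n\ge3).
\end{align*}
For $k\ge3$ put
\[
T_k=\begin{cases}S_{k-1}(x_1,\dots,x_{k-1})&\text{if $k$ is even},\\ S_k(-1,x_1,\dots,x_{k-1})&\text{if $k$ is odd}.\end{cases}
\]
Let $P_k\in\Z[w,x_1,\dots,x_{k-1}]$ be obtained from $T_k$ by substituting
\begin{equation}\label{subst}
A=2-\frac{16w}{(1+w)^2}
\end{equation}
and multiplying by $(1+w)^{2\deg_AT_k}$.

Let $q=e^{2\pi iz}$ and $\theta(z)=\sum_{n\in\Z}q^{n^2}$, and let $\chi$ be the nontrivial character modulo $4$. Define
\[
g_k(z)=\begin{cases}
\displaystyle\theta(z)^2\sum_{m,n\ge1}(-1)^{m-1}\chi(n)\,m^{k-2}q^{mn}&\text{if $k$ is even},\\[3ex]
\displaystyle\theta(2z)^2\sum_{m,n\ge1}\chi(mn)\,m^{k-2}q^{mn}&\text{if $k$ is odd},
\end{cases}
\]
and, for $j\ge1$,
\[
b_j(X)=\frac{2^{j+1}X^2}{j!}\prod_{0<l<j/2}(l^2-X^2)\quad(j\text{ even}),\qquad
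b_j(X)=\frac{2X}{j!}\prod_{\substack{0<l<j\\ l\text{ odd}}}(l^2-X^2)\quad(j\text{ odd}).
\]

\begin{theorem}\label{main}
There is a subgroup $\Gamma$ of index two in $\Gamma_1(4)$ such that the following holds for every $k\ge3$. The polynomial $P_k$ is absolutely irreducible. The hypersurface $P_k=0$ is birational to $W_k(\Gamma)$ if $k$ is odd, and to $W_k(\Gamma)/\{\pm1\}$ if $k$ is even. The function $g_k$ is a cusp form of weight $k$, of level $8$ for even $k$ and level $16$ for odd $k$. We have
\begin{equation}\label{mainformula}
\m(P_k)=\sum_{\substack{3\le\ell\le k\\ \ell\equiv k\ (2)}}c_{k,\ell}\,L'(g_\ell,0),
\end{equation}
where the rational numbers $c_{k,\ell}$ are defined by
\[
\sum_\ell c_{k,\ell}X^{\ell-2}=4^{\lfloor(k-1)/2\rfloor}\sum_{\substack{1\le j\le k-2\\ j\equiv k\ (2)}}b_j(X).
\]
In particular $c_{k,k}\neq0$.
\end{theorem}

The first two cases read
\begin{align}
\m\bigl((1+w)^2(1+x_1)^2(1+x_2)^2-64wx_1x_2\bigr)&=8L'\bigl(\eta(4z)^6,0\bigr),\label{k3}\\
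\m\bigl((1+w)^2\bigl((e_2-1)^2-4e_3(e_1+2)\bigr)+64we_3\bigr)&=16L'\bigl(\eta(2z)^4\eta(4z)^4,0\bigr),\label{k4}
\end{align}
where $e_1,e_2,e_3$ are the elementary symmetric functions of $x_1,x_2,x_3$. Formula \eqref{k3} is equivalent to a known identity \cite[(1.2)]{PRS}.

To see which newforms occur, write a modular form $G$ as $E+\sum_{f,d}\beta_{f,d}\,f(dz)$, where $E$ is an Eisenstein series and $f$ runs over normalized newforms. We call $\sum_d\beta_{f,d}f(dz)$ the \emph{$f$-part} of $G$, and we put $[G:f]=\sum_d\beta_{f,d}$. The integral \eqref{mellin} is invariant under scaling, so
\[
L'(G,0)=L'(E,0)+\sum_f\,[G:f]\,L'(f,0).
\]
Corollary \ref{examples} shows that the contribution of $\Delta$ to $\m(P_{12})$ is
\begin{equation}\label{deltaterm}
-2^9\cdot11\cdot34020\cdot8241\,\frac{L(\Delta,12)}{\pi^{12}}.
\end{equation}
Thus $P_{12}$ gives a relation of the kind that Rogers predicted, with the predicted number of variables and the predicted geometry. It does not give $L(\Delta,12)$ alone, because newforms of levels $2$, $4$ and $8$ also contribute.

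In Section \ref{levels} we define polynomials $P_{k,N}$ for all odd $N$. Theorem \ref{general} expresses their Mahler measures as modular $L$-values, and shows that every newform of level $N$ and even weight $k\ge4$ occurs with a nonzero coefficient.

Two of our tools are borrowed. Convolving functions along the locus $p_1+\dots+p_n=O$ is the idea behind Beilinson's Eisenstein symbol \cite{Be}. The exchange of summation indices in Lemma \ref{swap} is the method of Rogers and Zudilin \cite{RZ}, which is also used in \cite{Ro} and \cite{Br}. The new step is Lemma \ref{fibre}. For real $A<-2$ the circle $|x|=1$ lifts to two straight lines on the elliptic curve, so the group law tells us where every root of a summation polynomial lies.

\section{A formula for $\m(P_k)$}

The summation polynomials are unchanged by a quadratic twist, so we may work with
\[
\mathcal E:\quad(A-2)y^2=x^3+Ax^2+x .
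\]
The point $(-1,1)$ has order four, and its double is $(0,0)$. With this point, $\mathcal E$ is the universal curve for $\Gamma_1(4)$, and the cusps are $A=\pm2,\infty$. The double cover \eqref{subst} is branched only at the cusps $A=-2,\infty$. It therefore defines a subgroup $\Gamma$ of index two.

We use the following part of \cite[Theorem~1]{Se}, transferred from the short Weierstrass form by translating $x$. If $A^2\ne4$, then $S_n(x_1,\dots,x_n)=0$ if and only if there are points $p_i\in\mathcal E$ with $x(p_i)=x_i$ and $p_1+\dots+p_n=O$.

\begin{lemma}\label{geometry}
Let $n\ge2$ and $x_i=x(p_i)$. If $S_n(x_1,\dots,x_n)\neq0$, then
\begin{equation}\label{product}
S_{n+1}(x_1,\dots,x_n,Y)=S_n(x_1,\dots,x_n)^2\prod_{\epsilon_2,\dots,\epsilon_n=\pm1}\bigl(Y-x(p_1+\epsilon_2p_2+\dots+\epsilon_np_n)\bigr).
\end{equation}
Moreover, the irreducibility and birationality statements of Theorem \ref{main} hold.
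\end{lemma}

\begin{proof}
For $n=2$ this is the addition law, since
\[
S_3(x_1,x_2,Y)=(x_1-x_2)^2Y^2-2\bigl((x_1+x_2)(x_1x_2+1)+2Ax_1x_2\bigr)Y+(x_1x_2-1)^2.
\]
For $n\ge3$ we may take the $p_i$ generic. By induction $S_{n+1}=S_{n-1}^4\prod_yS_3(y,x_n,Y)$, where $y$ runs over the roots of $S_n$ in its last variable. Apply the case $n=2$ to each factor, and use $S_{n-1}^2\prod_y(x_n-y)=S_n$. This gives \eqref{product}.

Let $\rho=O$ for even $k$, and $\rho=(-1,1)$ for odd $k$. Over $\C(w)$, the zero set of $T_k$ is the image under $x$ of
\[
Z=\{(p_1,\dots,p_{k-1}):\ \rho+p_1+\dots+p_{k-1}=O\}\cong\mathcal E^{k-2},
\]
so it is irreducible. The roots in \eqref{product} are generically distinct, also when $p_1=(-1,1)$. Hence $T_k$ is irreducible over $\C(w)$. Taking leading coefficients repeatedly in \eqref{product}, we find a monomial in the $x_i$ whose coefficient in $T_k$ is $\pm1$. So a factor of $P_k$ which depends only on $w$ must be a power of $1+w$. But at $w=-1$ the polynomial $P_k$ becomes a nonzero multiple of the leading coefficient of $T_k$ in $A$. Thus $P_k$ is irreducible over $\C$.

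Suppose that a point of $Z$ remains in $Z$ when the $p_i$ with $i\in I$ are negated. Then $2\sum_{i\in I}p_i=O$. At a generic point this forces $I$ to be empty, or else $I$ to be everything and $2\rho=O$. This proves the birationality statement.
\end{proof}

We now fix a real number $A<-2$, and compute Mahler measures in the variables $x_i$ only. Write $A=-\kappa-1/\kappa$ with $0<\kappa<1$. Let $K,K'$ be the complete elliptic integrals of modulus $\kappa$, put $t=K'/K$, and regard $\kappa=\kappa(t)$ as a function of $t>0$. The curve is $\C/(\Z+it\Z)$, with
\[
x(v)=\frac1{\kappa\sn^2(2Kv)},\qquad x(-v)=x(v),\qquad x(v+it/2)=\frac1{x(v)}.
\]
Put $Q=e^{-\pi t}$ and $e(v)=e^{2\pi iv}$. The logarithm of Jacobi's product for $\sn$ \cite[\S22.5]{WW} is
\begin{equation}\label{logx}
\log(-x(v))=\frac{\pi t}2+2\pi iv+2\sum_{r\ge1}\frac{e(rv)-Q^re(-rv)}{r(1+Q^r)}\qquad(0<\im v<t/2).
\end{equation}
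In particular, for real $s$ we have
\begin{equation}\label{omega}
x(s+it/4)=-e(\omega(s)),\qquad\omega(s)=s+\frac1\pi\sum_{r\ge1}\frac{\sin2\pi rs}{r\cosh(\pi rt/2)}.
\end{equation}
In sums over $r\in\Z$, the term $r=0$ will always mean the limit of the summand as $r\to0$.

\begin{lemma}\label{fibre}
Let $\xi=x(\alpha+i\beta t)\ne\infty$ with $\alpha,\beta$ real, and put $M_n(\xi)=\m(S_n(\xi,x_2,\dots,x_n))$. Let $\delta_n$ be the distance from $\beta+n/4$ to $\frac12\Z$. Then $M_2(\xi)=\log^+|\xi|$, and for $n\ge2$,
\begin{equation}\label{recursion}
M_{n+1}(\xi)=2M_n(\xi)+2^{n-2}\sum_{r\in\Z}\frac{e(r\alpha)\sinh(2\pi r\delta_nt)}{r\cosh^n(\pi rt/2)}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{omega}, $|x|=1$ on the lines $\im v=\pm t/4$. The function $1/x$ is holomorphic between them. Hence $|x|\ge1$ on the strip $|\im v|\le t/4$, and $|x|\le1$ on its translate by $it/2$. For $0\le\delta\le1/4$, the real part of \eqref{logx} gives the Fourier series
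\begin{equation}\label{fourier}
\log\bigl|x\bigl(s\pm i(\tfrac14-\delta)t\bigr)\bigr|=\sum_{r\in\Z}\frac{\sinh(2\pi r\delta t)}{r\cosh(\pi rt/2)}\,e(rs).
\end{equation}
The case $\delta=1/4$ is obtained as a limit in $L^1$.

Parametrize the unit circles by $x_j=x(s_j+it/4)$ with $s_j\in\mathbb R/\Z$. By \eqref{omega}, Haar measure becomes $\omega'(s_j)\,\d s_j$, where
\begin{equation}\label{density}
\omega'(s)=\sum_{r\in\Z}\sech(\pi rt/2)\,e(rs)
\end{equation}
is an even function. Apply Jensen's formula to \eqref{product}. The leading coefficient contributes $2M_n(\xi)$. The $2^{n-1}$ roots are the values of $x$ at
\[
\alpha+\sum_{j=2}^n\epsilon_js_j+it\Bigl(\beta+\frac14\sum_{j=2}^n\epsilon_j\Bigr).
\]
Modulo periods, half of these points lie on the line $\im v=(\beta+\frac{n-1}4)t$, and half lie on its translate by $it/2$. One of the two lines has the form $\im v=\pm(\frac14-\delta_n)t$. On that line $|x|\ge1$, and on the other $|x|\le1$. Since $\omega'$ is even, the roots contribute
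\[
2^{n-2}\int_{[0,1]^{n-1}}\log\bigl|x\bigl(\alpha+s_2+\dots+s_n\pm i(\tfrac14-\delta_n)t\bigr)\bigr|\prod_{j=2}^n\omega'(s_j)\,\d s_j.
\]
This is a convolution, and \eqref{fourier} and \eqref{density} evaluate it.
\end{proof}

Next we let $A$ vary. If $w=e^{\pm i\varphi}$ with $0<\varphi<\pi$, then $A=2-4\sec^2(\varphi/2)<-2$. So Lemma \ref{fibre} applies on the whole circle $|w|=1$, apart from two points. By Landen's transformation,
\[
\sin\frac\varphi2=\frac{1-\kappa(t)}{1+\kappa(t)}=\kappa(2/t).
\]
The half-argument formula for $\sn$ gives $x(\frac14+\frac{it}4)=\kappa-i\sqrt{1-\kappa^2}$. Thus \eqref{omega} at $s=1/4$ is Jacobi's identity $\arcsin\kappa(t)=2\sum_{n\ge1}\chi(n)\sech(\pi nt/2)/n$. It follows that
\begin{equation}\label{phi}
\varphi(t)=8\sum_{m,n\ge1}\frac{\chi(mn)}n\,e^{-\pi mn/t}.
\end{equation}
This function increases from $0$ to $\pi$, and $\pi-\varphi(t)=O(e^{-\pi t/4})$.

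\begin{lemma}\label{swap}
Let $h$ be an odd Schwartz function with $h(s)=O(e^{-|s|})$. Put
\[
\Phi_h(t)=\sum_{r\in\Z}\frac{h(\pi rt/2)}r,\qquad H(t)=\sum_{m\ge1}\chi(m)\,h(\pi mt/2).
\]
Then $H$ decays faster than any power at $0$ and at $\infty$, and
\begin{equation}\label{swapformula}
\frac1\pi\int_0^\infty\Phi_h(t)\,\d\varphi(t)=4\int_0^\infty H(t)\,\theta(it/2)^2\,\frac{\d t}t.
\end{equation}
\end{lemma}

\begin{proof}
We have $2H(t)=\sum_{m\in\Z}\chi(m)h(\pi mt/2)$, and $\chi$ has mean zero. Poisson summation therefore gives the decay at $0$. The decay at $\infty$ is clear.

Let $r>0$ be real. Insert the derivative of \eqref{phi}, and replace $t$ by $mt/r$ in each term:
\begin{align*}
\frac1\pi\int_0^\infty\frac{h(\pi rt/2)}r\,\d\varphi(t)
&=8\sum_{m,n\ge1}\chi(mn)\frac mr\int_0^\infty h(\pi rt/2)\,e^{-\pi mn/t}\,\frac{\d t}{t^2}\\
&=8\sum_{m,n\ge1}\chi(mn)\int_0^\infty h(\pi mt/2)\,e^{-\pi rn/t}\,\frac{\d t}{t^2}\\
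&=4\int_0^\infty H(t)\sech(\pi r/t)\,\frac{\d t}{t^2}.
\end{align*}
The inequality $rt/2+mn/t\ge\frac12(rt/2+1/t)+\sqrt{rmn/2}$ shows that everything converges absolutely, even after summing over integers $r\ge1$. The first and last expressions are even in $r$. They also agree at $r=0$ by dominated convergence, because $h(s)=O(|s|)$ and $\int t\,\d\varphi(t)<\infty$. Now sum over $r\in\Z$, and use
\[
\sum_{r\in\Z}\sech(\pi r/t)=\theta\bigl(i/(2t)\bigr)^2=t\,\theta(it/2)^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $h_j(s)=\tanh s\,\sech^js$. Apply Lemma \ref{fibre} with $\beta=1/4$. Then $M_2=0$, while $\delta_n=1/4$ for even $n$ and $\delta_n=0$ for odd $n$. For odd $k$ we take $\alpha=0$, so that $\xi=-1$. For even $k$ we integrate against $\omega'(\alpha)\,\d\alpha$, which multiplies the $r$th term of \eqref{recursion} by $\sech(\pi rt/2)$. In both cases we find, for fixed $A<-2$,
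\begin{equation}\label{fixedA}
\m(T_k)=4^{\lfloor(k-3)/2\rfloor}\sum_{\substack{1\le j\le k-2\\ j\equiv k\ (2)}}\Phi_{h_j}(t).
\end{equation}
Since $\m(1+w)=0$, the number $\m(P_k)$ is the integral of \eqref{fixedA} against $\d\varphi/\pi$.

For $s>0$ we have
\[
h_j(s)=\sum_{m\ge1}\chi(m)b_j(m)e^{-ms}\quad(j\text{ odd}),\qquad
h_j(s)=\sum_{m\ge1}(-1)^{m-1}b_j(m)e^{-2ms}\quad(j\text{ even}).
\]
For $j=1,2$ these follow from $h_1=-\sech'$ and $h_2=-\frac12\tanh''$. The other cases follow from $(j+1)(j+2)h_{j+2}=j^2h_j-h_j''$. So when $h=h_j$, the function $H(t)\theta(it/2)^2$ is obtained from $b_j(X)$ by replacing $X^{\ell-2}$ with $g_\ell(it/4)$ for odd $j$, and with $g_\ell(it/2)$ for even $j$. Formula \eqref{mainformula} now follows from \eqref{swapformula} and \eqref{mellin}, once we know that the $g_k$ are cusp forms.

The form $\theta^2$ has weight one and level $4$, and it vanishes at the cusps $a/c$ with $c\equiv2\pmod4$. Let $k$ be even. The series $E=\sum_{m,n}\chi(n)m^{k-2}q^{mn}$ is the Eisenstein series of weight $k-1$ and level $4$ attached to the cusp $0$, so it vanishes at $a/c$ unless $c$ is odd. Hence $-E(z+\frac12)=E(z)-2^{k-1}E(2z)$ has level $8$, and vanishes at $a/c$ unless $c\equiv2\pmod4$. Its product with $\theta^2$ is $g_k$, which is therefore a cusp form.

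Let $k$ be odd. The second factor of $g_k$ has level $16$. It is a multiple of $E_{k-1}(z+\frac14)-E_{k-1}(z-\frac14)$, where $E_{k-1}$ is the Eisenstein series of level one; for $k=3$ we use its nonholomorphic completion. This difference vanishes at $a/c$ whenever $a/c+\frac14$ and $a/c-\frac14$ have the same denominator, which is the case unless $c\equiv4\pmod8$. At the remaining cusps $\theta(2z)^2$ vanishes.
\end{proof}

\section{Formulas for higher levels}\label{levels}

For odd $N\ge3$ and $k\ge3$ put
\[
T_{k,N}=\prod_{\pm\sigma}S_k\bigl(1/x(\sigma),x_1,\dots,x_{k-1}\bigr),
\]
where $\sigma$ runs over the points of exact order $N$ on $\mathcal E$, up to sign. The usual recursion for division polynomials, evaluated at the point $(0,0)$ of order two, shows that the $N$th one has constant term $\pm1$. Hence $1/x(\sigma)$ is integral over $\Z[A]$, and $T_{k,N}\in\Z[A,x_1,\dots,x_{k-1}]$. Define $P_{k,N}$ by substituting \eqref{subst} and clearing denominators as before. We also put $P_{k,1}=P_k$.

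\begin{theorem}\label{general}
Let $k\ge3$, and let $N\ge1$ be odd. The polynomial $P_{k,N}$ is absolutely irreducible, and $P_{k,N}=0$ is birational to $W_k(\Gamma\cap\Gamma_1(N))$ or to its quotient by an involution. We have
\begin{equation}\label{generalformula}
\m(P_{k,N})=\sum_{\ell=2}^kL'(G_\ell,0),
\end{equation}
where the $G_\ell\in M_\ell(\Gamma_1(16N))$ are the forms with rational coefficients constructed below. If $k$ is even, then $[G_k:f]\neq0$ for every newform $f$ of weight $k$ and level $N$, with any character.
\end{theorem}

The last assertion depends on the following lemma.

\begin{lemma}\label{rankin}
Let $f=\sum a_nq^n$ be a newform of even weight $k\ge4$, odd level $N$ and character $\psi$. Put
\[
E_\psi(z)=\sum_{m,l\in\Z}\frac{\chi(m)\bar\psi(l)}{(Nmz+l)^{k-1}},\qquad g(z)=\theta(z)^2E_\psi(z+\tfrac12).
\]
Then the $f$-part of $g$ is a nonzero multiple of
\begin{equation}\label{oldform}
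f(2z)-2\bar a_2f(4z)+2^{k+1}\bar\psi(2)f(8z).
\end{equation}
In particular $[g:f]\ne0$.
\end{lemma}

\begin{proof}
The series $E_\psi$ is a nonzero multiple of the Eisenstein series of level $4N$ and character $\chi\psi$ attached to the cusp $1/N$. Its Fourier expansion is a multiple of $\sum_{m,n\ge1}\chi(m)\gamma(n)n^{k-2}q^{mn}$, where $\gamma(n)=\sum_{l\bmod N}\bar\psi(l)e(ln/N)$. Since $\gamma(2n)=\psi(2)\gamma(n)$, we get
\begin{equation}\label{shift}
E_\psi(z+\tfrac12)=2^{k-1}\psi(2)E_\psi(2z)-E_\psi(z).
\end{equation}
As before, this series vanishes at $a/c$ unless $c\equiv2\pmod4$, so $g\in S_k(8N,\psi)$.

Take the trace of \eqref{shift} from level $8N$ to level $4N$. The result is an Eisenstein series which vanishes at the cusps with $c\not\equiv2\pmod4$. Every form of level $4N$ and character $\chi\psi$ vanishes at the other cusps, because the character is nontrivial on their unipotent stabilizers. So the trace is zero. Since $\theta^2$ has level $4$, it follows that $g$ is orthogonal to $S_k(4N,\psi)$.

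The Fricke involution $W$ of level $8N$ carries $S_k(4N,\psi)$ onto the space of forms in $S_k(8N,\bar\psi)$ which are invariant under $z\mapsto z+\frac12$. This translation is unitary, so $g|W$ contains only odd powers of $q$. The translation commutes with the Hecke operators of odd index, so the same is true of the $\bar f$-part of $g|W$, where $\bar f=\sum\bar a_nq^n$. That part is therefore a multiple of
\[
\bar f(z)-\bar a_2\bar f(2z)+2^{k-1}\bar\psi(2)\bar f(4z).
\]
Up to a constant independent of $j$, the operator $W$ sends $\bar f(2^jz)$ to $2^{-jk}f(2^{3-j}z)$. Hence the $f$-part of $g$ is a multiple of \eqref{oldform}.

We show that the multiple is nonzero. Let $F=\theta^2E_\psi$, and let $U$ send $\sum c_nq^n$ to $\sum c_{2n}q^n$. We have $U\theta^2=\theta^2$, so \eqref{shift} gives
\[
Ug=\bigl(2^{k-1}\psi(2)-U\bigr)F.
\]
On the span of $f(z),f(2z),f(4z)$, the eigenvalues of $U$ have absolute value $0$ or $2^{(k-1)/2}$, by Deligne's bound. So it is enough to show that $\langle F,f(4z)\rangle\ne0$. The Atkin--Lehner operator $W_4$ exchanges the cusps $1/N$ and $\infty$. Up to nonzero constants, it fixes $\theta^2$ and sends $f(4z)$ to $f(z)$. By Rankin's method \cite[\S\S2--3]{Sh}, the inner product is a nonzero multiple of
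\[
\sum_{n\ge1}\frac{\bar a_n}{n^{k-1}}\sum_{d\mid n}\chi(d)=\frac{L(\bar f,k-1)\,L(\bar f\otimes\chi,k-1)}{L(\chi\bar\psi,k-1)}.
\]
These Euler products converge absolutely when $k\ge4$, so they do not vanish.

Finally, $1-2\bar a_2+2^{k+1}\bar\psi(2)$ is an algebraic integer congruent to $1$ modulo $2$. Thus $[g:f]\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
For $N=1$ take $G_\ell=c_{k,\ell}\,g_\ell$ for the weights in \eqref{mainformula}, and $G_\ell=0$ otherwise. If $k$ is even, $g_k$ is a nonzero multiple of the form $g$ in Lemma \ref{rankin}. So this case follows from Theorem \ref{main}. From now on let $N\ge3$.

We have $1/x(\sigma)=x(\sigma+(0,0))$. The zero set of $T_{k,N}$ is therefore the image of the variety of tuples $(w,\sigma,p_1,\dots,p_{k-1})$ with $\sigma+(0,0)+\sum p_i=O$. The group $\Gamma$ surjects onto $\mathrm{SL}_2(\Z/N\Z)$, because $\Gamma_1(4)$ does and $\mathrm{SL}_2(\Z/N\Z)$ is generated by elements of odd order. So this variety is irreducible, and it is $W_k(\Gamma\cap\Gamma_1(N))$. As in Lemma \ref{geometry}, the roots in the last variable are generically distinct, some monomial has coefficient $\pm1$, and generically the only identification is $(\sigma,p)\sim(-\sigma,-p)$. This proves the geometric statements.

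Fix $A<-2$. By M\"obius inversion,
\[
\m(T_{k,N})=\frac12\sum_{d\mid N}\mu(N/d)\sum_{\alpha,\beta}M_k\bigl(x(\alpha+i\beta t)\bigr),
\]
where $\alpha$ and $\beta-\frac12$ run over $\frac1d\Z/\Z$. Expand each term with \eqref{recursion}. The initial term $M_2$ is zero unless $|\beta|<\frac14$ modulo $1$. In that case it is given by \eqref{fourier} with $\delta=\frac14-|\beta|$, and $\delta<\frac14$ because $d$ is odd. The sum over $\alpha$ keeps only the indices $r$ divisible by $d$. We conclude that $\m(T_{k,N})=\Phi_h(t)$, where $h$ is a rational linear combination of functions
\[
\frac{\sinh(us)}{\cosh^n(ds)},\qquad d\mid N,\quad 1\le n\le k-1,\quad u\in\Z,\quad 0\le u<nd.
\]
Thus $h$ is a rational function of $e^{-s}$. It vanishes at $0$ and $\infty$, and its poles are $4N$th roots of unity, of order at most $k-1$ as poles. Hence
\[
h(s)=\sum_{m\ge1}\sum_{\nu=0}^{k-2}c_\nu(m)\,m^\nu e^{-ms}\qquad(s>0),
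\]
where the $c_\nu:\Z\to\mathbb Q$ have period $4N$ and $c_0(0)=0$. Since $h$ is odd, comparing its expansions at $s=\pm\infty$ gives $c_\nu(-m)=(-1)^\nu c_\nu(m)$. Define
\[
G_{\nu+2}(z)=4\,\theta(2z)^2\sum_{m,n\ge1}c_\nu(m)\chi(n)\,m^\nu q^{mn}.
\]
On expanding $c_\nu$ in Dirichlet characters, we see that the double sum is a holomorphic Eisenstein series of weight $\nu+1$ on $\Gamma_1(16N)$ \cite[\S4.7]{Mi}. It has no constant term because $\chi(0)=c_0(0)=0$. The right side of \eqref{swapformula} is the value at $s=0$ of the Mellin transform $(2\pi)^{-s}\Gamma(s)\sum_\ell L(G_\ell,s)$. This proves \eqref{generalformula}.

Now let $k$ be even, and let $f$ be a newform of weight $k$, level $N$ and character $\psi$. Only the step $n=k-1$ of \eqref{recursion} contributes to $G_k$. The divisors $d<N$ contribute forms of level $16d$, which have no $f$-part. For $d=N$, the numbers $4N\delta_{k-1}$ are $N-2|b|$, where $b$ runs over the integers with $|b|<N/2$. So the relevant part of $h$ is $2^{k-4}$ times
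\[
\sum_{|b|<N/2}\frac{\sinh((N-2|b|)s)}{\cosh^{k-1}(Ns)}=\frac{\cosh(Ns)\cosh s-1}{\sinh s\,\cosh^{k-1}(Ns)}.
\]
Its poles are $s_j=\pi ij/(2N)$ with $j$ odd. The coefficient of $(s-s_j)^{1-k}$ is a fixed nonzero constant times
\[
\lambda(j)=\frac{\chi(j)}{\sin(\pi j/(2N))}.
\]
This is an even function of the odd integer $j$, with period $2N$, so we regard it as a function on $\Z/N\Z$. By the Lipschitz summation formula, the terms with $\nu=k-2$ add up to a nonzero multiple of $\sum_j\lambda(j)(s-s_j)^{1-k}$. Put $z=it/2$. The corresponding part of $H(t)$ is a nonzero multiple of
\[
\sum_{m,j\text{ odd}}\frac{\chi(m)\lambda(j)}{(2Nmz+j)^{k-1}}
=2^{1-k}\sum_{m,l\in\Z}\frac{\chi(m)\lambda(2l)}{\bigl(Nm(z+\frac12)+l\bigr)^{k-1}},
\]
where we have put $j=Nm+2l$.

The terms with $\gcd(l,N)=d>1$ form a series of level $8N/d$, so they can be discarded. On the units modulo $N$, expand $\lambda(2l)$ in characters. Only $\bar\psi$ contributes to the $f$-part. The character $\psi$ is even, and by the partial fraction expansion of $1/\sin$, the coefficient of $\bar\psi$ is a nonzero multiple of
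\[
\sum_{\substack{j\bmod 2N\\ j\text{ odd}}}\frac{\psi(j)\chi(j)}{\sin(\pi j/(2N))}=\frac{4N}\pi L(\chi\psi,1)\neq0.
\]
Hence $[G_k:f]$ is a nonzero multiple of $[g:f]$, and Lemma \ref{rankin} applies.
\end{proof}

\begin{corollary}\label{examples}
Formulas \eqref{k3} and \eqref{k4} hold. If $f_6$ is the newform in $S_6(\Gamma_0(8))$, then
\begin{equation}\label{k6}
\m(P_6)=256L'\bigl(\eta(2z)^{12},0\bigr)-\frac{64}3L'(f_6,0)+\frac{256}3L'\bigl(\eta(2z)^4\eta(4z)^4,0\bigr).
\end{equation}
If $f_{12}$ is the newform in $S_{12}(\Gamma_0(4))$, then
\begin{equation}\label{k12}
g_{12}(z)=-34020\bigl(\Delta(2z)+48\Delta(4z)+8192\Delta(8z)\bigr)+33000f_{12}(2z)+g^{\mathrm{new}}(z),
\end{equation}
where $g^{\mathrm{new}}$ lies in the new subspace of level $8$. The contribution of $\Delta$ to $\m(P_{12})$ is \eqref{deltaterm}.
\end{corollary}

\begin{proof}
The spaces $S_3(16,\chi)$ and $S_4(\Gamma_0(8))$ are spanned by $\eta(4z)^6$ and $\eta(2z)^4\eta(4z)^4$ respectively. These forms must therefore be $g_3$ and $g_4$. Also $c_{3,3}=8$ and $c_{4,4}=16$.

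The proof of Lemma \ref{rankin} shows that $g_k$ is orthogonal to $S_k(\Gamma_0(4))$ for even $k$. A newform $f$ of level $4$ contains only odd powers of $q$, so $f(z)$ is orthogonal to $f(2z)$. Hence the $f$-part of $g_k$ is a multiple of $f(2z)$. The space $S_6(\Gamma_0(8))$ is spanned by $f_6$, $\eta(2z)^{12}$ and $\eta(4z)^{12}$. Since $g_6=q-12q^2+\cdots$, we get $g_6=f_6-12\eta(4z)^{12}$. With $c_{6,6}=-64/3$ and $c_{6,4}=256/3$, this gives \eqref{k6}.

There is no newform of weight $12$ and level $2$. By Lemma \ref{rankin}, formula \eqref{k12} holds with some constants $\beta$ and $\gamma$ in place of $-34020$ and $33000$. The form $g^{\mathrm{new}}$ contains only odd powers of $q$, and
\begin{align*}
g_{12}&=(1+4q+4q^2+4q^4+\cdots)(q-1024q^2+59048q^3-1048576q^4+\cdots)\\
&=q-1020q^2+54956q^3-816480q^4+\cdots.
\end{align*}
So $\beta+\gamma=-1020$ and $24\beta=-816480$, which proves \eqref{k12}. Finally $[g_{12}:\Delta]=-34020\cdot8241$ and $c_{12,12}=2^{21}/10!$, which gives \eqref{deltaterm}.
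\end{proof}

\section{Speculation and Conclusion}

The system \eqref{mainformula} is triangular, so each single value $L'(g_k,0)$ is a rational linear combination of $\m(P_k),\m(P_{k-2}),\dots$. Our method thus separates the weights, but it does not separate the newforms of a given weight. The presence of level $8$ agrees with the geometry, since $\Gamma$ is conjugate to $\Gamma_0(8)$ modulo $\pm1$. We do not know whether a Kuga--Sato variety has a model whose Mahler measure is a rational multiple of $L(\Delta,12)/\pi^{12}$ alone. It is suggestive that the combination of $\Delta$'s in \eqref{k12} is, up to a constant, the Fricke transform of the form $\Delta(z)+24\Delta(2z)+2^{11}\Delta(4z)$ used in \cite{Ro}. This is why the number $8241$ appears both there and in \eqref{deltaterm}. Rogers factors his form into two Eisenstein series of weight six, while our polynomials give factors of weights one and eleven. A family of polynomials which gave more balanced factors might isolate $\Delta$.

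\end{document}
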